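\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\Ps}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\oc}{\mathcal{O}}
\newcommand{\hc}{\mathcal{H}}
\newcommand{\nc}{\mathcal{N}}
\newcommand{\ec}{\mathcal{E}}
\newcommand{\xc}{\mathcal{X}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\pr}{\mathrm{prim}}
\newcommand{\rig}{\mathrm{rig}}

\begin{document}

\title[Large families of hypersurfaces and the Tate conjecture]
{Monodromy of a large family of hypersurfaces\\ and the Tate conjecture}
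\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\subset\Ps^{m+1}$ be a smooth hypersurface of degree $d$ over a finitely generated field of characteristic $p>0$. Let $c(X)$ be the number of its coefficients minus the transcendence degree of their ratios. We prove the Tate conjecture for $X$ when $m=2n$ and $c(X)\leq\varepsilon d^{n+2}$, where $\varepsilon>0$ depends only on $m$. For surfaces in $\Ps^3$, this allows arbitrary algebraic relations among the coefficients, up to a fixed positive proportion of their number. In every dimension, we prove the generalized Tate conjecture in coniveau one when $c(X)\leq\varepsilon d^{m+1}$. There is no restriction on $p$.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to prove the Tate conjecture, in every positive characteristic, for the generic member of any family of hypersurfaces of small codimension.

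Let $X\subset\Ps^{m+1}$ ($m\geq1$) be a smooth hypersurface of degree $d$ over a field $K$ finitely generated over $\bF_p$. Let $K_0\subseteq K$ be the subfield generated by the ratios of the coefficients of its equation. Then $X$ comes from the generic point of a smooth connected locally closed subscheme $T$ of the space of smooth hypersurfaces over $\bF_p$, and $K_0$ is the function field of $T$. We shrink $T$ whenever convenient. Put
$$
c(X):=\binom{d+m+1}{m+1}-\dim T,
$$
so that $T$ has codimension $c(X)-1$. Fix a prime $\ell\neq p$. We write $H^i(X)$ for $H^i(X_{\overline K};\overline\bQ_\ell)$, and $H^m(X)^{\pr}$ for the primitive cohomology, which is a representation of $\pi_1(T)$. We are concerned with the following conjecture (\cite{Tate}), and with the first case of Grothendieck's generalization of it.

\begin{conjecture}[Tate]\label{tate}
If $m=2n$, every class in $H^{2n}(X)(n)$ fixed by an open subgroup of the absolute Galois group of $K$ is a linear combination of classes of algebraic cycles.
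\end{conjecture}

\begin{conjecture}[Generalized Tate conjecture in coniveau one]\label{gtate}
Let $H'\subseteq H^m(X)$ be a subrepresentation of $\pi_1(T)$. Assume that at each closed point of $T$, with residue field $\bF_q$, the eigenvalues of the geometric Frobenius on $H'$ are divisible by $q$. Then $H'$ is supported on a divisor of $X$.
\end{conjecture}

In characteristic $p$, the Tate conjecture for divisors is known for abelian varieties and products of curves (see \cite{Tate}), for K3 surfaces (see \cite{MP} for odd $p$), and for many varieties with $h^{2,0}=1$ (\cite{HYZ}). Recent preprints treat abelian varieties in higher codimension (\cite{BJ}, \cite{OAI}) and ordinary Calabi-Yau threefolds (\cite{Brantner}). For hypersurfaces of large degree, the known cases lie essentially at two extremes. At one are special equations related to abelian varieties, such as Fermat's. At the other is the generic equation, $c(X)=1$, for which the conjecture is a form of the Noether-Lefschetz Theorem (\cite{SGA7}, XIX; \cite{Deligne}, 4.4; see also \cite{Ji}).

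Over $\mathbb C$, the Hodge loci of small codimension were studied by Green and Voisin for surfaces (\cite{Green}, \cite{Voisin}), and by Otwinowska in all dimensions (\cite{O1}, \cite{O2}). She proved that, for $d\gg0$, a Hodge class on a hypersurface of dimension $2n$ is algebraic if its Hodge locus has codimension at most $d^{n+\gamma}$, for a certain small $\gamma>0$. Her proof ends with a monodromy theorem for the hypersurfaces containing a given subscheme. That theorem was developed by Otwinowska and Saito (\cite{OS}), and Di Gennaro and Franco proved its optimal form (\cite{DGF}).

Throughout the paper we set
$$
\nu:=m+2,\qquad \kappa:=16\nu^4,\qquad
\varepsilon_m:=\frac{1}{\nu^{2\nu}\,(m+1)!\,(8\kappa)^{m+1}}.
$$
Our main result is the following.

\begin{theorem}\label{thm1}
Assume $m=2n$ and $c(X)\leq\varepsilon_m d^{n+2}$. Then Conjecture \ref{tate} holds for $X$, for every $\ell\neq p$, and $\ell$-adic homological equivalence agrees with numerical equivalence on $X_{\overline K}$. The Tate classes are spanned by the class of a linear section and by the components of the intersection of $X$ with $n$ suitable hypersurfaces of degree $<d$.
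\end{theorem}

A surface in $\Ps^3$ has about $d^3/6$ coefficients, and the theorem applies to every family of codimension less than $\varepsilon_2d^3-1$. Nothing is assumed on $p$, on the Newton polygon, or on the existence of a lifting of the classes to characteristic zero. For every $n$, the exponent $n+2$ cannot be raised without proving the Tate conjecture for all smooth surfaces of large degree in $\Ps^3$ (Remark \ref{exponent}). On the other hand, $\varepsilon_m$ is very small, and the hypothesis excludes hypersurfaces defined over a finite field.

We will deduce Theorem \ref{thm1} from a statement on the monodromy of $T$. Following \cite{OS} and \cite{DGF}, for a closed subscheme $Z\subset X$ let $H^m(X)^{\pr}_Z$ be the space of primitive parts of the classes supported on $Z$. Let $H^m(X)^{\pr}_{\perp Z}$ be its orthogonal in $H^m(X)^{\pr}$, that is, the kernel of the restriction to $H^m(Z)$. Fix an isomorphism $\overline\bQ_\ell\cong\overline\bQ_p$. We say that a representation of $\pi_1(T)$ is \emph{without unit roots} if, on some dense open subset of $T$, none of its Frobenius eigenvalues is a $p$-adic unit.

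\begin{theorem}\label{thm2}
Let $r$ be an integer with $m/2<r\leq m$, and assume $c(X)\leq\varepsilon_md^{r+1}$. Then there are $m+1-r$ forms of degree $\lfloor d/8\kappa\rfloor$ over $K_0$, cutting on $X$ a subscheme $Z$ of dimension $r-1$, such that
$$
H^m(X)^{\pr}=H^m(X)^{\pr}_Z\oplus H^m(X)^{\pr}_{\perp Z}.
$$
The first summand is without unit roots, and no irreducible constituent of the second is without unit roots.
\end{theorem}

\begin{corollary}\label{cor}
If $c(X)\leq\varepsilon_md^{m+1}$, then Conjecture \ref{gtate} holds for $X$.
\end{corollary}

The general plan of the proof is Otwinowska's (\cite{O2}). From the tangent space to $T$ one extracts forms $g_i$ of low degree. One then studies the periods whose numerators lie in high powers of the ideal $(g_i)$, in order to pass from $T$ to a linear system with base locus $Z$. The invariant classes of such a system are supported on $Z$, much as in \cite{DGF}, Section 4. Over $\mathbb C$, the relevant periods vanish because of the Hodge filtration. In characteristic $p$ they need not vanish, and the new point is to show that they decay exponentially for the $p$-adic norm (Proposition \ref{decay}).

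In Section 2 we derive Theorem \ref{thm1} and Corollary \ref{cor} from Theorem \ref{thm2}. Section 3 contains the $p$-adic argument, and Theorem \ref{thm2} is proved in Section 4.

\section{Proof of Theorem \ref{thm1} as a consequence of Theorem \ref{thm2}}

Denote by $\pi^{\mathrm{geom}}$ the kernel of $\pi_1(T)\to Gal(\overline\bF_p/\bF_p)$.

\begin{proposition}\label{finite}
In the situation of Theorem \ref{thm2}, every class in $H^m(X)^{\pr}$ with finite orbit under $\pi^{\mathrm{geom}}$ lies in $H^m(X)^{\pr}_Z$.
\end{proposition}

\begin{proof}
The classes with finite orbit in $H^m(X)^{\pr}_{\perp Z}$ form a subrepresentation of $\pi_1(T)$, on which $\pi^{\mathrm{geom}}$ acts through a finite group. Suppose it contains an irreducible subrepresentation $H'$. Some power of any Frobenius element commutes with the image of $\pi_1(T)$ in $GL(H')$, and so acts as a scalar. Hence there is a number $\lambda$ such that, at every closed point with residue field $\bF_q$, all eigenvalues on $H'$ have $p$-adic valuation $\lambda v_p(q)$. The intersection form is nondegenerate on $H^m(X)^{\pr}_{\perp Z}$, so $H'^{\vee}(-m)$ is also a constituent of this space. Theorem \ref{thm2} now gives both $\lambda=0$ and $m-\lambda=0$, which is absurd.
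\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Theorem \ref{thm2} with $r=n+1$. Then $Z$ has dimension $n$, so $H^{2n}(X)^{\pr}_Z$ is spanned by the primitive parts of the classes of the components of $Z_{\overline K}$. Since $K$ is finitely generated, its Galois group has open image in $\pi_1(T)$. Thus the primitive part of a Tate class has finite orbit under $\pi^{\mathrm{geom}}$, and it lies in $H^{2n}(X)^{\pr}_Z$ by Proposition \ref{finite}. This proves Conjecture \ref{tate}.

It also shows that the algebraic classes span the orthogonal sum of $H^{2n}(X)^{\pr}_Z$ and the line generated by a linear section. The intersection form is nondegenerate there, so numerical and homological equivalence agree in codimension $n$. In the other codimensions the cohomology is spanned by linear sections.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm2} with $r=m$. The projection of $H'$ to $H^m(X)^{\pr}_{\perp Z}$ is without unit roots, hence zero. Therefore $H'$ is supported on the union of $Z$ and a hyperplane section.
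\end{proof}

\begin{remark}\label{exponent}
Let $\Sigma=\{f(x_0,\dots,x_3)=0\}$ be any smooth surface of degree $d\geq2$ over $K$. Add variables $u_i,v_i$ ($1\leq i\leq n-1$), and define $X\subset\Ps^{2n+1}$ by $f(x)+\sum u_iG_i(x,u,v)=0$, where the $G_i$ have independent indeterminate coefficients. Then $X$ is smooth and $c(X)\leq\binom{d+n+2}{n+2}$. The cone $X\cap\{u=0\}$ over $\Sigma$ defines a correspondence $\Gamma:H^2(\Sigma)^{\pr}(1)\to H^{2n}(X)^{\pr}(n)$.

This construction makes sense over $\bZ$, and in characteristic zero the monodromy of the universal surface is irreducible. Hence ${}^t\Gamma\circ\Gamma$ is a scalar independent of $\Sigma$. The cone over a line is a linear space, and the primitive part of a linear $\Ps^j$ in a hypersurface of dimension $2j$ has square $-(1-d)^{j+1}/d$. So the scalar is $(1-d)^{n-1}\neq0$, and Conjecture \ref{tate} for $X$ implies it for $\Sigma$.
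\end{remark}

\section{A Monodromy Theorem in rigid cohomology}

From now on $K=K_0$. We assume that $T$ is affine, with \'etale coordinates $\tau_1,\dots,\tau_\mu$, and that one coefficient of the equation $F$ of $X$ is equal to $1$. Put $S:=K[x_0,\dots,x_{m+1}]$, and let $D_l:=\partial/\partial\tau_l$ act on $S$ through the coefficients. Put
$$
W:=\langle D_1F,\dots,D_\mu F\rangle\subseteq S_d,\qquad s:=d+\lceil d/2\rceil .
$$
Since the coefficients of $F$ generate $K$, no nonzero derivation of $K$ kills $F$. So $W$ has codimension $c(X)$ in $S_d$.

The primitive cohomology of the universal smooth hypersurface is an overconvergent $F$-isocrystal, and we denote by $\hc$ its pull-back to any family. On a lifting of the family it is the primitive de Rham cohomology with its Gauss-Manin connection (\cite{Berthelot}, Th\'eor\`eme 5; see also \cite{PT}, Section 2).

Suppose we are given forms $g_1,\dots,g_e$ of degree $a$, with $e\leq\nu$ and with coefficients regular on $T$, such that
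\begin{equation}\label{hyp}
1\leq a\leq d/8\kappa,\qquad g_iS_{s-a}\subseteq W\cdot S_{s-d}\quad\text{for all } i.
\end{equation}
Let $(G_\alpha)$ be the list of all products of $3\kappa$ of the $g_i$ (repetitions allowed) with a monomial of degree $d-3\kappa a$. For a closed point $\xi\in T$, let $U_\xi$ be the open subset of the affine space over $k(\xi)$, with coordinates $t=(t_\alpha)$, where the hypersurface $F_\xi+\sum t_\alpha G_{\alpha,\xi}=0$ is smooth. It contains $t=0$. The next theorem produces invariants for this linear system from a condition on slopes along $T$.

\begin{theorem}\label{mono}
Assume (\ref{hyp}). Let $\nc$ be a quotient of the $F$-isocrystal $\hc$ on $T$, all of whose slopes at the generic point are $<m$. Then, for every closed point $\xi\in T$,
$$
\dim H^0_{\rig}(U_\xi;\hc^\vee)\geq\operatorname{rank}\nc .
$$
\end{theorem}

\begin{notations}\label{nota}
(i) Let $A$ be a $p$-adically complete smooth lifting of $\oc(T)$, and lift the $\tau_l$ to $A$. Let $\oc$ be the completion of $A_{(p)}$. It is a discrete valuation ring with residue field $K$. Let $E$ be its fraction field, with $|p|=1/p$. Denote by $\sigma$ the lifting of Frobenius with $\sigma(\tau_l)=\tau_l^p$. The operators $D_l^{[i]}:=D_l^i/i!$ preserve $A$ and $\oc$, since the substitution $\tau_l\mapsto\tau_l+z$ extends to a homomorphism $A\to A[[z]]$. Lift $F$ and the $g_i$ to forms over $A$, keeping their names. Put
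$$
R:=\oc[x_0,\dots,x_{m+1}],\qquad \ga:=(g_1,\dots,g_e)\subset R.
$$

(ii) The value $\nc_A$ of $\nc$ is a finite projective $A[1/p]$-module, with a connection and a Frobenius $\Phi$. Put $V:=\nc_A\otimes E$ and $\Psi:=p^{-m}\Phi$. All slopes of $\Psi$ are negative. Fix a basis of $V$, and let $|\cdot|$ be the corresponding sup norm. As $\nc_A$ is a direct summand of a free module, it is closed in $V$, and evaluation at the Teichm\"uller lifting of a closed point is bounded for $|\cdot|$.

(iii) Let $\Omega:=\sum(-1)^ix_i\,dx_0\wedge\dots\widehat{dx_i}\dots\wedge dx_{m+1}$. For $k\geq1$ and $u\in R[1/p]$ homogeneous of degree $kd-\nu$, denote by $[u/F^k]\in V$ the image of the residue of $u\Omega/F^k$. Numerators in this symbol are always understood to have this degree. By \cite{Griffiths}, the residues generate the primitive de Rham cohomology, and
\begin{equation}\label{rules}
D_l[f]=[D_lf],\qquad [\partial f/\partial x_i]=0
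\end{equation}
for $f\in R[1/pF]$ homogeneous of degree $-\nu$ and $1-\nu$ respectively.

(iv) The letter $C$ denotes constants which may depend on all the above data, but not on $u$, on $k$, or on the power of $\ga$ considered.
\end{notations}

Theorem \ref{mono} rests on the following estimate, whose proof we postpone.

\begin{proposition}\label{decay}
There is a constant $C$ such that, for all integers $k\geq C$ and $\beta\geq0$, and all $u\in\ga^{2\kappa k+\beta}$,
$$
\big|[u/F^k]\big|\leq Ck^Cp^{-\beta/16\kappa}.
$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{mono}]
Evaluate the coefficients at the Teichm\"uller lifting of $\xi$. This gives a lifting $F+G_t$, with $G_t=\sum t_\alpha G_\alpha$, of the family over $U_\xi$. It also gives a surjection $\rho$ from the fibre of $\hc$ at $t=0$ onto the fibre $\nc_\xi$. Over the formal neighborhood of $t=0$, the map $\rho$ extends uniquely to a horizontal map $\rho_t$ from $\hc$ to the trivial connection with fibre $\nc_\xi$. By Taylor's formula,
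\begin{equation}\label{taylor}
\rho_t\Big(\operatorname{Res}\frac{P\,\Omega}{(F+G_t)^j}\Big)
=\sum_{i\geq0}\binom{-j}{i}\Big[\frac{P\,G_t^{\,i}}{F^{j+i}}\Big](\xi)
\end{equation}
for every monomial $P$ of degree $jd-\nu$.

The coefficients of $G_t^{\,i}$, as a polynomial in $t$, lie in $\ga^{3\kappa i}$. For large $i$, apply Proposition \ref{decay} with $k=j+i$ and $\beta=\kappa i-2\kappa j$. It shows that the coefficients of degree $i$ in (\ref{taylor}) are $O(i^Cp^{-i/16})$. So all the series (\ref{taylor}) converge on the polydisc $|t_\alpha|<p^{1/16}$, whose radius is greater than $1$.

The part of this polydisc where the discriminant of $F+G_t$ does not vanish is a strict neighborhood of the tube of $U_\xi$, and the residues generate $\hc$ on it. The linear relations and the differential equations among the residues are algebraic in $t$. The series (\ref{taylor}) satisfy them formally, hence analytically. Thus $\rho_t$ is a morphism of overconvergent isocrystals on $U_\xi$, from $\hc$ to a trivial one of rank equal to that of $\nc$. It is surjective at $t=0$, and the theorem follows.
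\end{proof}

We turn to Proposition \ref{decay}. The first task is to lower the order of the pole without dividing by $p$.

\begin{notations}
(i) For $k\geq1$ and $\beta\geq0$, let $M(k,\beta)\subset V$ be the $\oc$-module generated by the $[u/F^j]$ with $1\leq j\leq k$ and $u\in\ga^{j+\beta}$. It is finitely generated, it increases with $k$, and it decreases with $\beta$.

(ii) We call an integer $j\geq2\nu$ \emph{special} if its prime-to-$p$ part is $<2\nu$. We denote by $q(j)$ the largest power of $p$ dividing $j$. Counting separately for each prime-to-$p$ part, we see that an interval $[j,2j)$ contains at most $2\nu$ special integers, and that
\begin{equation}\label{sum}
\sum_{j<k,\ j\text{ special}}q(j)\leq4\nu k .
\end{equation}
Put $N:=2\nu^2$.

(iii) Let $D$ be one of the $D_l$ or one of the $\partial/\partial x_i$. For $u\in\ga^{j+q+\beta}$ we have
\begin{equation}\label{hasse}
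D^{[q]}\Big(\frac{u}{F^j}\Big)=\binom{-j}{q}\frac{(DF)^q\,u}{F^{j+q}}
+\sum_{i=0}^{q-1}\binom{-j}{i}\frac{u_i}{F^{j+i}},
\qquad u_i\in\ga^{j+i+\beta}.
\end{equation}
Indeed, $\theta:=\sum z^iD^{[i]}$ is a ring homomorphism $R\to R[[z]]$, and it sends $\ga$ into $(\ga,z)$. Write $\theta(F)=F+zF_1$ and expand $\theta(u)\theta(F)^{-j}$. Then $u_i$ is the coefficient of $z^{q-i}$ in $\theta(u)F_1^i$.
\end{notations}

The first lemma uses only the smoothness of $X$.

\begin{lemma}\label{jacobian}
Let $j\geq2\nu$ and $0\leq\beta\leq(\kappa-1)(j+1)$. Then $p^\nu M(j+1,\beta)\subseteq M(j,\beta)$. If $j$ is not special, then $M(j+1,\beta)=M(j,\beta)$.
\end{lemma}

\begin{proof}
Write $j=j'q$, where $q$ is the largest power of $p$ dividing $j$ for which $j'\geq2\nu$. If $j$ is not special, then $p\nmid j'$. If $j$ is special, then $j'/p<2\nu\leq2^\nu$, so $v_p(j')\leq\nu$. By Lucas' Theorem, $\binom jq=j'\binom{j-1}{q-1}$ has the same valuation as $j'$. It is therefore enough to show that $\binom jqM(j+1,\beta)\subseteq M(j,\beta)$.

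Put $k=j+1$, and consider $[\gamma P/F^k]$, where $\gamma$ is a product of $k+\beta$ of the $g_i$. We have
$$
\deg P=kd-\nu-a(k+\beta)\geq\tfrac78kd-\nu\geq\tfrac12kd\geq\nu qd .
$$
Modulo $p$, the forms $F$ and $(\partial F/\partial x_i)^q$ have no common zero, and their degrees are at most $qd$. By Macaulay's Theorem, the ideal they generate in $S$ contains all forms of degree $\geq\nu qd$. By Nakayama's Lemma the same holds in $R$. So we can write
$$
P=FP'+\sum_i(\partial F/\partial x_i)^qP_i .
$$
The term $[\gamma P'/F^j]$ lies in $M(j,\beta)$. For the other terms, apply (\ref{hasse}) to $\gamma P_i/F^{k-q}$ with $D=\partial/\partial x_i$. The left-hand side has class zero by (\ref{rules}), the leading coefficient is $\pm\binom jq$, and the remaining terms have class in $M(j,\beta)$.
\end{proof}

The same proof works with $\gamma=1$, that is, with the unit ideal in place of $\ga$. There are at most $2\nu(1+\log_pk)$ special integers below $k$, so we get
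\begin{equation}\label{apriori}
\big|[u/F^k]\big|\leq Ck^N\qquad\text{for all }u\in R .
\end{equation}
The next lemma will remove the loss at the special integers. It is the only place where $W$ is used.

\begin{lemma}\label{tangent}
Let $j$ be special, $q=q(j)$ and $0\leq\beta\leq(\kappa-1)(j+q)$. Then
$$
M(j+q,\beta+(\nu+1)q)\subseteq M(j,\beta)+\sum_lD_l^{[q]}M(j,\beta)+pM(j+q,\beta).
$$
\end{lemma}

\begin{proof}
The generators with a pole of order $\leq j$ lie in $M(j,\beta)$. Each of the others can be written as $[u/F^{j+q}]$ with $u\in\ga^{j+\beta+(\nu+1)q}$. Since $e\leq\nu$, we have $\ga^{\nu q}\subseteq(g_1^q,\dots,g_e^q)$. So we may assume $u=\gamma g_i^qP$, where $\gamma$ is a product of $j+q+\beta$ generators of $\ga$. As $j\geq q$ and $d\geq8\kappa$,
$$
\deg(g_i^qP)\geq\tfrac78(j+q)d-\nu\geq\tfrac74qd-\nu\geq q(s+\nu).
$$
Hence every monomial of $P$ is divisible by the $q$-th power of a monomial $x^I$ of degree $s-a$. By (\ref{hyp}), $g_ix^I$ lies in the ideal $(D_1F,\dots,D_\mu F)$ modulo $p$. Raising to the $q$-th power, we find
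$$
g_i^qP=\sum_l(D_lF)^qP_l+pP'.
$$
The term $p[\gamma P'/F^{j+q}]$ lies in $pM(j+q,\beta)$.

Now apply (\ref{hasse}) to $\gamma P_l/F^j$ with $D=D_l$. By (\ref{rules}), the class of the left-hand side lies in $D_l^{[q]}M(j,\beta)$. The congruence $(1+z)^{-j}\equiv(1+z^q)^{-j/q}$ modulo $p$ shows that $\binom{-j}{q}$ is a unit of $\bZ_p$, and that $p$ divides $\binom{-j}{i}$ for $0<i<q$. So the terms with $0<i<q$ have class in $pM(j+q,\beta)$, while the term with $i=0$ has class in $M(j,\beta)$. This gives the required expression for $[\gamma(D_lF)^qP_l/F^{j+q}]$.
\end{proof}

Let $\mathcal D_k$ be the set of all composites, of any length, of operators $D_l^{[i]}$ with $0\leq i\leq k$. Let $\Lambda_k\subset V$ be the $\bZ_p$-module generated by the $Dv$ with $D\in\mathcal D_k$ and $v\in M(2\nu,0)$.

\begin{lemma}\label{bounded}
If $u\in\ga^{\kappa k}$, then $[u/F^k]\in\Lambda_k$.
\end{lemma}

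\begin{proof}
We may assume $k>2\nu$. Define
$$
\beta(j):=N(\nu+1)\sum_{j'<j,\ j'\text{ special}}q(j').
$$
By (\ref{sum}) we have $\beta(j)\leq8\nu^3(\nu+1)j\leq(\kappa-1)j$. So it suffices to prove that $M(j,\beta(j))\subseteq\Lambda_k$ for $2\nu\leq j\leq k$. This is clear for $j=2\nu$. Assume it holds for some $j<k$. If $j$ is not special, it holds for $j+1$ by Lemma \ref{jacobian}.

Suppose $j$ is special. Put $q=q(j)$ and $\beta_i=\beta(j)+i(\nu+1)q$ for $0\leq i\leq N$. Then $\beta_i\leq\beta_N=\beta(j+1)\leq(\kappa-1)(j+1)$, and $M(j,\beta_i)\subseteq\Lambda_k$. Lemma \ref{tangent} gives
$$
M(j+q,\beta_{i+1})\subseteq\Lambda_k+pM(j+q,\beta_i)\qquad(0\leq i<N),
$$
and therefore
$$
M(j+1,\beta(j+1))\subseteq M(j+q,\beta_N)\subseteq\Lambda_k+p^NM(j+q,\beta_0).
$$
The interval $[j,j+q)$ contains at most $2\nu$ special integers. So Lemma \ref{jacobian} gives $p^NM(j+q,\beta_0)\subseteq M(j,\beta_0)\subseteq\Lambda_k$, and the induction is complete.
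\end{proof}

The hypothesis on the slopes enters through the following fact, proved in the Appendix (Lemma \ref{norms}). \emph{There are constants $\eta>0$, $L\geq1$, and ultrametric norms $\|\cdot\|_k$ ($k\geq1$) on the $E$-vector space $V$, such that:}
\begin{itemize}
\item[(a)] $|v|\leq k^L\|v\|_k$;
\item[(b)] $\|v\|_k\leq(k'/k)^L\|v\|_{k'}$ \emph{for} $k\leq k'$;
\item[(c)] $p^\eta\|v\|_k\leq\|\Psi v\|_{pk}$;
\item[(d)] $\|Dv\|_k\leq C|v|$ \emph{for all} $D\in\mathcal D_k$, \emph{including the identity.}
\end{itemize}
From (d), (\ref{apriori}) and Lemma \ref{bounded} we obtain
\begin{equation}\label{two}
\big\|[u/F^k]\big\|_k\leq Ck^N\ \text{ for }u\in R,\qquad
\big\|[u/F^k]\big\|_k\leq C\ \text{ for }u\in\ga^{\kappa k}.
\end{equation}
We now use Frobenius to turn this boundedness into decay, in the spirit of Dwork's trick.

\begin{proof}[Proof of Proposition \ref{decay}]
Let $\varphi$ be the endomorphism of $R$ which extends $\sigma$ and sends $x_i$ to $x_i^p$. Write $\varphi(F)=F^p-p\Delta$. We have $\varphi^*\Omega=p^{m+1}(x_0\cdots x_{m+1})^{p-1}\Omega$, and the residue map accounts for one factor $p$. Hence
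\begin{equation}\label{frob}
\Psi\Big[\frac{u}{F^k}\Big]=\sum_{l\geq0}\binom{k+l-1}{l}p^l
\Big[\frac{(x_0\cdots x_{m+1})^{p-1}\varphi(u)\Delta^l}{F^{p(k+l)}}\Big].
\end{equation}
More precisely, let $u$ be a monomial. The series converges in $\nc_A$ by (\ref{apriori}). At every Teichm\"uller point, (\ref{frob}) follows from the usual formula for Frobenius on the Monsky-Washnitzer cohomology of the complement of a smooth hypersurface (\cite{AKR}, Sections 2 and 3). An element of $\nc_A$ vanishing at all these points is zero. The general case follows by semilinearity.

For $\beta\geq0$, put
$$
B(\beta):=\sup\big\{\|[u/F^k]\|_k\ :\ k\geq3L,\ u\in\ga^{2\kappa k+\beta}\big\}.
$$
This is finite by (\ref{two}). Take such $k$ and $u$, and put $b=2\kappa k+\beta$. Since $\varphi(\ga)\subseteq\ga^p+pR$, formula (\ref{frob}) takes the form
$$
\Psi[u/F^k]=\sum_{l\geq0}\ \sum_{i=0}^bp^{i+l}[u_{il}/F^{k_l}],
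\qquad k_l=p(k+l),\quad u_{il}\in\ga^{p(b-i)} .
$$
We have $(1+l/k)^L\leq\exp(l/3)\leq p^{l/2}$. So (b) and (c) give
$$
p^\eta\big\|[u/F^k]\big\|_k\leq\sup_{i,l}\,y_{il},
\qquad y_{il}:=p^{-(i+l)/2}\big\|[u_{il}/F^{k_l}]\big\|_{k_l}.
$$

If $i+2\kappa l\leq\beta/2$, then $p(b-i)\geq2\kappa k_l+\beta$, and so $y_{il}\leq B(\beta)$.

Otherwise $i+l>\beta/4\kappa$, and we claim that $y_{il}\leq Cp^{-(i+l)/4}$. When $b-i\geq\kappa(k+l)$, this follows from the second inequality in (\ref{two}). When $b-i<\kappa(k+l)$, we have $i+\kappa l>\kappa k$, hence $i+l>k$ and $k_l\leq2p(i+l)$. The claim then follows from the first inequality in (\ref{two}).

Altogether,
$$
p^\eta B(\beta)\leq\max\big\{B(\beta),\ Cp^{-\beta/16\kappa}\big\}.
$$
As $\eta>0$ and $B(\beta)$ is finite, we get $B(\beta)\leq Cp^{-\beta/16\kappa}$. The proposition now follows from (a).
\end{proof}

\section{Proof of Theorem \ref{thm2}}

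\subsection{The set-up}
Assume the hypotheses of Theorem \ref{thm2}, and put $a:=\lfloor d/8\kappa\rfloor$. By the choice of $\varepsilon_m$,
\begin{equation}\label{numerical}
1\leq\nu^{2\nu}c(X)\leq\frac{(d/8\kappa)^{r+1}}{(r+1)!}<\binom{a+r+1}{r+1}.
\end{equation}
In particular $a\geq1$ and $\dim T>0$, so $K$ is infinite. We first construct $Z$.

\begin{lemma}\label{forms}
There are forms $g_1,\dots,g_{m+1-r}\in S_a$ satisfying (\ref{hyp}) which cut on $X$ a subscheme $Z$ of dimension $r-1$.
\end{lemma}

\begin{proof}
For $0\leq j\leq d$, put
$$
J_j:=\{g\in S_j\ :\ gS_{s-j}\subseteq W\cdot S_{s-d}\},\qquad h(j):=\dim S_j/J_j .
$$
Since $W\subseteq J_d$, we have $h(d)\leq c(X)$. Let $1\leq b\leq\lceil d/2\nu\rceil$ and $j+b\leq d$. Then $s-j>\nu(b-1)$, so every monomial of degree $s-j$ is divisible by some $x_i^b$. Hence $g\mapsto(x_i^bg)_i$ embeds $S_j/J_j$ in $(S_{j+b}/J_{j+b})^\nu$, and $h(j)\leq\nu h(j+b)$. We can go from $a$ to $d$ in at most $2\nu$ such steps. By (\ref{numerical}),
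\begin{equation}\label{hilbert}
h(a)\leq\nu^{2\nu}c(X)<\binom{a+r+1}{r+1}.
\end{equation}

Suppose that all the forms in $J_a$ vanish on an integral subvariety $Z'\subseteq X_{\overline K}$ of dimension $r$. Since $2(m-r)<m$, the integral cohomology of $X_{\overline K}$ in degree $2(m-r)$ is generated by the class of a linear section. This holds both for \'etale cohomology at the primes different from $p$ and for crystalline cohomology (\cite{SGA7}, XI). The cycle classes of $Z'$ (see \cite{Gros} for the crystalline one) then show that $d$ divides $\deg Z'$. In particular $\deg Z'>a$.

A general projection maps $Z'$ birationally onto a hypersurface of the same degree in $\Ps^{r+1}$. So no nonzero form of degree $a$ on this $\Ps^{r+1}$ vanishes on $Z'$, in contradiction with (\ref{hilbert}). Thus the base locus of $J_a$ on $X$ has dimension at most $r-1$, and we can take $m+1-r$ general elements of $J_a$.
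\end{proof}

Shrink $T$ so that the $g_i$ have regular coefficients, the fibres $Z_\xi$ have dimension $r-1$, and their cohomology forms lisse sheaves. Then the fibre of $H^m(X)^{\pr}_Z$ at a closed point $\xi$ is $H^m(X_\xi)^{\pr}_{Z_\xi}$. Let $U_\xi$ be as in Section 3.

We will use the following results on smooth varieties over finite fields.

(i) The isocrystal $\hc$ and the $\ell$-adic primitive cohomology have the same characteristic polynomials of Frobenius at closed points (\cite{KM}), and they are pure of weight $m$.

(ii) The trace formula and Poincar\'e duality hold for lisse sheaves and for overconvergent $F$-isocrystals. If the coefficients are pure of weight $w$, then $H^i_c$ has weights $\leq w+i$, and $H^i$ has weights $\geq w+i$ (\cite{Deligne}, 3.3; \cite{Kedlaya}; \cite{AC}).

(iii) For every irreducible overconvergent $F$-isocrystal with coefficients in $\overline\bQ_p\cong\overline\bQ_\ell$, there is an irreducible lisse Weil sheaf, called its companion, with the same characteristic polynomials of Frobenius (\cite{AE}, Section 4, after a constant twist making the determinant finite).

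\subsection{The proof}
Fix a closed point $\xi\in T$. Let $I\subseteq H^m(X_\xi)^{\pr}$ be the space of invariants of the geometric fundamental group of $U_\xi$, based at $t=0$. The next lemma is an $\ell$-adic version of the description of the invariant cocycles in \cite{DGF}, 4.2.

\begin{lemma}\label{invariants}
We have $I\subseteq H^m(X_\xi)^{\pr}_{Z_\xi}$ and $\dim I=\dim H^0_{\rig}(U_\xi;\hc^\vee)$.
\end{lemma}

\begin{proof}
Let $\xc\subset\Ps^{m+1}\times U_\xi$ be the total space of the family, and let $\lambda\in I$. The Leray spectral sequence of $\xc\to U_\xi$ degenerates by the Hard Lefschetz Theorem. So $\lambda$ is the restriction of a class $\tilde\lambda\in H^m(\xc)$, which we can choose in the part of weight $m$.

The common zeros of the $G_{\alpha,\xi}$ are those of the $g_{i,\xi}$. Hence $\xc^\circ:=\xc\backslash(Z_\xi\times U_\xi)$ is open in an affine bundle over an open subset of $\Ps^{m+1}$. An affine bundle does not change cohomology. An open immersion of smooth varieties induces a surjection on the weight $m$ part of $H^m$, because $H^{m+1}$ with supports in the complement has weights $\geq m+1$. Therefore the restriction of $\tilde\lambda$ to $\xc^\circ$ comes from a class $\omega\in H^m(\Ps^{m+1})$. Then $\lambda-\omega|_{X_\xi}$ vanishes on $X_\xi\backslash Z_\xi$, and its primitive part is $\lambda$. This proves the inclusion.

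Put $\delta=\dim U_\xi$. By (i), the primitive cohomology has the same $L$-function over $U_\xi$ in the two theories. In each theory, $H^{2\delta}_c$ is dual to $H^0$ of the dual coefficients, which embeds in the fibre at $t=0$. So $H^{2\delta}_c$ is pure of weight $m+2\delta$, while by (ii) all the other $H^i_c$ have smaller weights. Hence both dimensions in the statement are equal to the number of reciprocal poles of weight $m+2\delta$ of the $L$-function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Write $H$, $H_Z$ and $H_{\perp Z}$ for the three spaces in the statement.

First, $H/H_{\perp Z}$ embeds in $H^m(Z)$, and $m>\dim Z$. So at a closed point with residue field $\bF_q$, its Frobenius eigenvalues $\alpha$ are algebraic integers divisible by $q$ (\cite{SGA7}, XXI, 5.2.2). By duality, the eigenvalues on $H_Z$ are the numbers $q^m/\alpha$. These are the complex conjugates of the $\alpha$, so they too are divisible by $q$. Thus both $H_Z$ and $H/H_{\perp Z}$ are without unit roots.

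Let $b^+$ be the sum of the dimensions of the irreducible constituents of $H$ which are without unit roots, counted with multiplicity. We claim that
\begin{equation}\label{claim}
b^+\leq\dim H_Z .
\end{equation}
Granting this, no constituent of $H/H_Z$ is without unit roots. Then $H/(H_Z+H_{\perp Z})$ is zero, since it is a quotient of both $H/H_Z$ and $H/H_{\perp Z}$. For dimension reasons $H=H_Z\oplus H_{\perp Z}$, and the theorem follows.

To prove (\ref{claim}), consider the irreducible constituents of $\hc\otimes\overline\bQ_p$ on $T$. By (i), (iii) and Chebotarev's Theorem, their companions are the irreducible constituents of $H$. Newton polygons are constant on a dense open subset of $T$ (\cite{Katz}, 2.3). So $b^+$ is also the total rank of those constituents of $\hc\otimes\overline\bQ_p$ whose generic slopes are all positive.

If $\ec$ and $\ec'$ are two nonisomorphic constituents, we have an exact sequence
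$$
0\to H^0_{\rig}(T;\ec^\vee\otimes\ec')_\Phi\to\operatorname{Ext}^1(\ec,\ec')
\to H^1_{\rig}(T;\ec^\vee\otimes\ec')^\Phi .
$$
The first term has the same dimension as $\operatorname{Hom}(\ec,\ec')=0$. The last term vanishes by (ii), because $\ec^\vee\otimes\ec'$ is pure of weight $0$. Hence the constituents with positive generic slopes make up a direct summand $\hc^+$ of rank $b^+$. It is the largest subobject with positive generic slopes, so it is defined over $\bQ_p$.

By Poincar\'e duality, $\nc:=(\hc^+)^\vee(-m)$ is a quotient of $\hc$. It has rank $b^+$, and its generic slopes are $<m$. Theorem \ref{mono} and Lemma \ref{invariants} now give
$$
b^+\leq\dim H^0_{\rig}(U_\xi;\hc^\vee)=\dim I\leq\dim H^m(X_\xi)^{\pr}_{Z_\xi}=\dim H_Z ,
$$
which is (\ref{claim}).
\end{proof}

\section{Appendix}

The following lemma is a form of the classical relation between Frobenius slopes and the logarithmic growth of horizontal sections (\cite{Dwork}). We include a proof.

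\begin{lemma}\label{norms}
With Notations \ref{nota}, there are $\eta>0$, $L\geq1$ and norms $\|\cdot\|_k$ on $V$ with the properties (a)--(d) of Section 3.
\end{lemma}

\begin{proof}
Let $\mathbf e$ be the chosen basis of $V$. Let $|\cdot|_i$ be the sup norm in the basis $\Psi^i\mathbf e$, so that $|\cdot|_0=|\cdot|$. Since $\sigma$ is an isometry, there is $L\geq1$ such that
\begin{equation}\label{n1}
|\Psi v|_{i+1}=|v|_i,\qquad |v|_i\leq p^L|v|_{i+1}\qquad(i\geq0).
\end{equation}
Embed $\oc$ in the ring of Witt vectors of $\overline K$, compatibly with Frobenius. As the slopes of $\Psi$ are negative, the Dieudonn\'e-Manin Theorem gives $\eta>0$ and $C_0$ such that
\begin{equation}\label{n2}
|v|_i\leq C_0p^{-\eta i}|v|\qquad(i\geq0).
\end{equation}

Next we show that there is an integer $i_0\geq0$ such that
\begin{equation}\label{n3}
|D_l^{[j]}v|_i\leq|v|_i\qquad\text{whenever } j\leq p^{i-i_0}.
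\end{equation}
Write $\sum_jz^jD_l^{[j]}\mathbf e=\mathbf e\,Y(z)$, with $Y(z)=\sum Y_jz^j$. The operator $D_l$ is bounded and $|j!|\geq p^{-j}$. So there is $i_0$ with $|Y_j|\leq p^{i_0j}$ for all $j$ and $l$. Since $\Psi$ is horizontal, the corresponding matrix for the basis $\Psi^i\mathbf e$ is
$$
\sum_j\sigma^i(Y_j)\big((\tau_l+z)^{p^i}-\tau_l^{p^i}\big)^j .
$$
For $1\leq j\leq p^{i-i_0}$, the integer $\binom{p^i}{j}$ is divisible by $p^{i_0}$. So the coefficients of this matrix are integral up to order $p^{i-i_0}$ in $z$, and (\ref{n3}) follows from the Leibniz rule.

Now define
$$
\|v\|_k:=\sup_{i\geq0}\ p^{\eta i}\,\min\{1,p^i/k\}^L\,|v|_i .
$$
This is finite by (\ref{n2}). The term $i=0$ gives (a). Property (b) holds term by term, and (c) follows from (\ref{n1}) by shifting $i$.

For (d), let $D\in\mathcal D_k$ and $i_1=i_0+\lceil\log_pk\rceil$. If $i\geq i_1$, then (\ref{n2}) and (\ref{n3}) give $p^{\eta i}|Dv|_i\leq C_0|v|$. If $i<i_1$, then (\ref{n1}) gives
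$$
p^{\eta i}(p^i/k)^L|Dv|_i\leq(p^{i_1}/k)^L\,p^{\eta i_1}|Dv|_{i_1}\leq p^{L(i_0+1)}C_0|v| .
$$
This proves (d).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKR} T. G. Abbott, K. S. Kedlaya, D. Roe, \emph{Bounding Picard numbers of surfaces using $p$-adic cohomology}, S\'emin. Congr. 21, Soc. Math. France (2010); arXiv:math/0601508.

\bibitem{AC} T. Abe, D. Caro, \emph{Theory of weights in $p$-adic cohomology}, Amer. J. Math. 140 (2018).

\bibitem{AE} T. Abe, H. Esnault, \emph{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. 52 (2019); arXiv:1607.07112.

\bibitem{Berthelot} P. Berthelot, \emph{G\'eom\'etrie rigide et cohomologie des vari\'et\'es alg\'ebriques de caract\'eristique $p$}, M\'em. Soc. Math. France 23 (1986).

\bibitem{Brantner} L. Brantner, \emph{The Tate conjecture for ordinary Calabi-Yau threefolds}, arXiv:2610.13939.

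\bibitem{BJ} M. Broe, R. Jiang, \emph{The Tate conjecture for abelian fourfolds}, arXiv:2611.30237.

\bibitem{Deligne} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).

\bibitem{SGA7} P. Deligne, N. Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}, Lecture Notes in Math. 340, Springer (1973).

\bibitem{DGF} V. Di Gennaro, D. Franco, \emph{Monodromy of a family of hypersurfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009); arXiv:0803.1627.

\bibitem{Dwork} B. Dwork, \emph{On $p$-adic differential equations II}, Ann. of Math. 98 (1973).

\bibitem{Green} M. Green, \emph{A new proof of the explicit Noether-Lefschetz theorem}, J. Differential Geom. 27 (1988).

\bibitem{Griffiths} P. Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969).

\bibitem{Gros} M. Gros, \emph{Classes de Chern et classes de cycles en cohomologie de Hodge-Witt logarithmique}, M\'em. Soc. Math. France 21 (1985).

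\bibitem{HYZ} P. Hamacher, Z. Yang, X. Zhao, \emph{On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics}, arXiv:2207.11904.

\bibitem{Ji} L. Ji, \emph{The Noether-Lefschetz theorem in arbitrary characteristic}, arXiv:2107.12962.

\bibitem{Katz} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem{KM} N. Katz, W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem{Kedlaya} K. S. Kedlaya, \emph{Fourier transforms and $p$-adic ``Weil II''}, Compos. Math. 142 (2006); arXiv:math/0210149.

\bibitem{MP} K. Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. 201 (2015).

\bibitem{OAI} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint (2026), github.com/openai/math.

\bibitem{O1} A. Otwinowska, \emph{Composantes de petite codimension du lieu de Noether-Lefschetz: un argument asymptotique en faveur de la conjecture de Hodge pour les hypersurfaces}, J. Algebraic Geom. 12 (2003).

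\bibitem{O2} A. Otwinowska, \emph{Sur les vari\'et\'es de Hodge des hypersurfaces}, arXiv:math/0401092.

\bibitem{OS} A. Otwinowska, M. Saito, \emph{Monodromy of a family of hypersurfaces containing a given subvariety}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem{PT} S. Pancratz, J. Tuitman, \emph{Improvements to the deformation method for counting points on smooth projective hypersurfaces}, Found. Comput. Math. 15 (2015); arXiv:1307.1250.

\bibitem{Tate} J. Tate, \emph{Conjectures on algebraic cycles in $\ell$-adic cohomology}, in Motives, Proc. Sympos. Pure Math. 55, Part 1 (1994).

\bibitem{Voisin} C. Voisin, \emph{Une pr\'ecision concernant le th\'eor\`eme de Noether}, Math. Ann. 280 (1988).

\end{thebibliography}

\end{document}
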